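\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Recovery of a two-dimensional medium from its echoes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the two-dimensional wave equation when the receiver always coincides with the source. We prove that the echoes recorded on an arbitrary open set $U$ up to time $T$ determine the sound speed and the potential within travel time $T/2$ of $U$. This range is optimal. The coefficients are smooth, but they need not be small, generic, analytic or non-trapping. An unknown Riemannian surface containing a known patch $U$ is determined as well, unless every point of $U$ lies on a closed geodesic of one fixed length. Two non-isometric tori show that this exception occurs. The proof rests on a $\overline\partial$-equation for the Taylor coefficients, at the diagonal, of the difference of two wave kernels.
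\end{abstract}

\textbf{Key words:} backscattering, $\overline\partial$-equation, local density of states, boundary control method.

\section{Introduction}
We study what can be recovered by a sensor that listens only to itself. Let $u=u(t,y;x)$ be the solution of
\begin{equation}\label{wave}
u_{tt}=c^2\Delta_y u-vu,\quad y\in\mathbb R^2,\qquad u|_{t=0}=\delta(y-x),\quad u_t|_{t=0}=0,
\end{equation}
where $c,v$ are smooth real functions, $0<c\le{\rm const}$, and $v$ is bounded below. The {\it echo} at $x$ is $u(t,x;x)$. It is given for $|t|<T$ and for $x$ in an open set $U$. This set can be arbitrarily small and can lie inside the inhomogeneity. No values with $y\neq x$ are given. When $T=\infty$, the echoes carry the same information as the local density of states on $U$.

In the usual formulations, the source and the receiver move independently. Lakshtanov and Vainberg \cite{lv} use the $\overline\partial$-method to reconstruct generic planar $L^p$-potentials, $p>1$, locally from the Dirichlet-to-Neumann map. Uniqueness for all such potentials was proved in \cite{cw}, \cite{fe}, following the work of Bukhgeim \cite{bu}. In the time domain, the boundary control method of Belishev and Kurylev \cite{bk}, \cite{kkl} recovers an arbitrary metric and potential; see \cite{hlos} for interior measurements on complete manifolds. These methods combine waves from different sources, so they need the Green function off the diagonal.

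Our main result is that in two dimensions the diagonal is enough. The echoes determine $c$ and $v$ at every point that a signal from $U$ can reach and return from in time less than $T$. We also treat the case when the surface itself is unknown outside $U$.

Let $F$ be the difference of the wave kernels of two media with equal echoes. The proof follows the diagram
\[
F=0\text{ on the diagonal}\ \to\ F\text{ is flat there}\ \to\ F=0\text{ nearby}\ \to\ \text{equal media}.
\]
The last two steps are unique continuation and boundary control. The first step is the new one, and it cannot be based on the differential equations alone. For example, if $\theta,\theta'$ are unit vectors, then
\[
\cos t\,[\cos\theta\cdot(x-y)-\cos\theta'\cdot(x-y)]
\]
is symmetric, solves the free wave equation in both $x$ and $y$, and vanishes when $x=y$. We show that the first non-zero Taylor coefficient of $F$ at the diagonal is holomorphic in the position of the sensor. Therefore it cannot vanish on one open part of $U$ and be non-zero on a neighboring part. It follows that the time at which the two media begin to respond differently does not depend on the position of the sensor. On the other hand, this time decreases when the sensor moves toward a point where the coefficients differ. The holomorphic coefficient is an analogue of the Hopf differential, and of the differential attached to a polynomial integral of a geodesic flow \cite{ko}.

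Earlier results with coincident sources and receivers restrict the medium. For far-field backscattering by potentials, there are local and generic uniqueness theorems \cite{er}, \cite{st}. For point sources on a sphere in $\mathbb R^3$, Rakesh and Uhlmann \cite{ru} prove uniqueness when the angular derivatives of the difference of the potentials are controlled; see \cite{bl} for stability. When the sensors fill an open set in a known homogeneous exterior, Lavrent'ev's low-frequency method reduces some problems to the inversion of a Riesz potential \cite{la}, \cite{bdkt}. This needs data for all times. Liu \cite{liu} recovers the shape of a homogeneous planar cavity from the diagonal of its Green function on an open set. Wang, Wyman and Xi \cite{wwx} recover the metric of a compact manifold from the local Weyl function at all points, provided that the spectrum is simple. We need neither all times nor a simple spectrum.

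Our data depend on three variables, and the coefficients on two. We do not solve the formally determined backscattering problem, where the sensors lie on a curve or at infinity. We do show that in the plane an arbitrarily thin layer of sensors removes all restrictions on smooth coefficients. No stability estimate is claimed.

\section{Main results}
By a {\it medium} we mean a connected complete smooth Riemannian surface $(M,g)$ without boundary, together with a smooth real potential $v$ that is bounded below. We denote the distance, the open balls and the area form by $d$, $B(x,r)$ and $dA$. The operator $P=-\Delta_g+v$ is essentially self-adjoint \cite{ch}. Let $W(t,x,y)$ be the kernel of $\cos(t\sqrt P)$ with respect to $dA$. It vanishes when $d(x,y)>|t|$. For real $h\in C_0^\infty(\mathbb R)$, the convolution $h*W$ in $t$ is smooth, real, and symmetric in $x,y$. It is annihilated by $\partial_t^2+P$ in each space variable. Thus the echo
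\[
e(t,x)=W(t,x,x)
\]
is well defined as a distribution in $t$. Problem (\ref{wave}) corresponds to $g=c^{-2}dx^2$, and then $u(t,x;x)\,dx=e(t,x)\,dA$.

We will use the following form of the heat kernel asymptotics (see Appendix, part I). Fix $x$ and $0<\varrho_0<\varrho$. Let $\chi\in C_0^\infty(-\varrho,\varrho)$ be real, even, and equal to one near $[-\varrho_0,\varrho_0]$. Put
\begin{equation}\label{us}
h_s(t)=\chi(t)\frac{e^{-t^2/4s}}{\sqrt{4\pi s}},\qquad u_s(z)=\int h_s(t)W(t,z,x)\,dt.
\end{equation}
There are smooth functions $p_s>0$ such that, as $s\to+0$, uniformly in $z\in B(x,\varrho)$,
\begin{equation}\label{var}
u_s(z)=p_s(z)+O(e^{-\varrho_0^2/4s}),\qquad 4s\ln p_s(z)\to-d(x,z)^2.
\end{equation}
Moreover, if $K$ is the Gaussian curvature, then
\begin{equation}\label{mp}
4\pi s\,p_s(x)=1+s\left(K(x)/3-v(x)\right)+O(s^2).
\end{equation}

Consider now two media $(M_j,g_j,v_j)$, $j=1,2$. A non-empty set $U$ is identified with an open subset of each surface, and $0<T\le\infty$. Objects related to the two media carry the index $j$. We assume that the echoes agree:
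\begin{equation}\label{data}
e_1\,dA_1=e_2\,dA_2\quad\text{on }(-T,T)\times U.
\end{equation}

\begin{lemma}\label{lU}
If (\ref{data}) holds and $g_1,g_2$ are conformal on $U$, then $g_1=g_2$ and $v_1=v_2$ on $U$.
\end{lemma}
{\bf Proof.} Take $\varrho<T$ in (\ref{us}). The leading term of (\ref{mp}) gives $dA_1=dA_2$, and hence $g_1=g_2$ on $U$. The next term gives $v_1=v_2$. \qed

Suppose that the media coincide on $U$. For $x\in U$, let $R(x)\in(0,\infty]$ be the supremum of the radii $r$ for which there is a Riemannian isometry
\begin{equation}\label{Phi}
\Phi_x:B_1(x,r)\to B_2(x,r),\qquad v_1=v_2\circ\Phi_x,\qquad \Phi_x={\rm id}\ \text{ near }x.
\end{equation}
Two local isometries on a connected open set coincide if they coincide near one point. Hence the maps (\ref{Phi}) extend each other, and the supremum is attained.

\begin{theorem}\label{tR}
If $g_1=g_2$ on $U$ and (\ref{data}) holds, then the function $\min(R,T/2)$ is locally constant on $U$.
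\end{theorem}

We will derive two uniqueness theorems from this statement. The first one contains the result for problem (\ref{wave}).

\begin{theorem}\label{tplane}
Let $M_1=M_2=M$, and let $g_1,g_2$ be conformal on $M$. Then (\ref{data}) holds if and only if $g_1=g_2$ and $v_1=v_2$ on the set
\[
\{z\in M:\ d_1(z,U)<T/2\}.
\]
In particular, the echoes on any open set for all times determine the coefficients $c,v$ of (\ref{wave}) in the whole plane.
\end{theorem}

\begin{theorem}\label{tsurf}
Let $U$ be connected, let $g_1=g_2$ on $U$, and let (\ref{data}) hold. Then at least one of the following statements is true.
\begin{itemize}
\item[(i)] For every $x\in U$, the isometry (\ref{Phi}) exists with $r=T/2$. If $T=\infty$, this means that the two media are isometric.
\item[(ii)] There is $L<T$ such that every point of $U$ lies on a closed geodesic of length $L$ in $M_1$, and also on a closed geodesic of length $L$ in $M_2$.
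\end{itemize}
\end{theorem}

{\bf Remark.} Statement (ii) fails as soon as one point of $U$ lies on no closed geodesic of $M_1$. This is so, for instance, if $M_1$ has at most countably many closed geodesics, as negatively curved surfaces do. Nothing has to be assumed about $M_2$.

For a closed surface, let $\varphi_n$ be an orthonormal basis of eigenfunctions of $P$ with eigenvalues $\lambda_n$. The echoes for $T=\infty$ are equivalent to the functions
\begin{equation}\label{ldos}
N_\lambda(x)=\sum_{\lambda_n=\lambda}|\varphi_n(x)|^2,\qquad x\in U,\quad\lambda\in\mathbb R.
\end{equation}
So both theorems apply to these phaseless spectral data, whatever the multiplicities are. The next result shows that (ii) cannot be omitted.

\begin{theorem}\label{ttori}
There are two non-isometric real-analytic Riemannian tori, with $v=0$, that share an open set $U$ on which their metrics and all the functions (\ref{ldos}) coincide.
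\end{theorem}

\section{Proof of Theorem \ref{tR}}
By Lemma \ref{lU}, $P_1=P_2$ on $U$. Let $D\subset U$ be a disk in an isothermal coordinate $z\in\mathbb C$, so that $g=e^{2\sigma}|dz|^2$ on $D$. The function $F=h*(W_1-W_2)$ satisfies
\begin{equation}\label{two}
4\partial_z\overline\partial_zF=e^{2\sigma(z)}(\partial_t^2+v(z))F,\qquad
4\partial_w\overline\partial_wF=e^{2\sigma(w)}(\partial_t^2+v(w))F
\end{equation}
for $z,w\in D$. The following lemma is the only place where it is essential that the dimension is two.

\begin{lemma}\label{ljet}
Let $I$ be an open interval. Let $F(t,z,w)$ be a smooth solution of (\ref{two}) in $I\times D\times D$ such that
\[
F(t,z,w)=F(t,w,z),\qquad F(t,z,z)=0.
\]
If $F=0$ on $I\times\omega\times\omega$ for some non-empty open $\omega\subset D$, then $F$ vanishes to infinite order at all points $(t,z,z)$, $t\in I$, $z\in D$.
\end{lemma}
{\bf Proof.} We use the variables $\zeta=(z+w)/2$ and $\eta=z-w$. Then
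\begin{equation}\label{ops}
\partial_z\overline\partial_z+\partial_w\overline\partial_w=\tfrac12\partial_\zeta\overline\partial_\zeta+2\partial_\eta\overline\partial_\eta,\qquad
\partial_z\overline\partial_z-\partial_w\overline\partial_w=\partial_\zeta\overline\partial_\eta+\overline\partial_\zeta\partial_\eta.
\end{equation}
Let $F_n(t,\zeta,\eta)$ be the homogeneous term of degree $n$ in the Taylor series of $F$ in $\eta,\overline\eta$. We have $F_0=0$. Also $F_1=0$, since $F$ is even in $\eta$.

Let $n\ge2$, and assume that $F_m=0$ for all $m<n$, $t\in I$, $\zeta\in D$. Then the right-hand sides of (\ref{two}) are $O(|\eta|^n)$. The terms of degree $n-2$ in the sum of the two equations give $\partial_\eta\overline\partial_\eta F_n=0$. Hence
\[
F_n=a(t,\zeta)\,\eta^n+b(t,\zeta)\,\overline\eta^{\,n}.
\]
By (\ref{ops}), the terms of degree $n-1$ in the difference of the two equations give
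\[
\overline\partial_\zeta a\cdot\eta^{n-1}+\partial_\zeta b\cdot\overline\eta^{\,n-1}=0.
\]
Since $n\geq2$, the two monomials are linearly independent, and we obtain
\[
\overline\partial_\zeta a=0,\qquad\partial_\zeta b=0.
\]
For each $t\in I$, the holomorphic functions $a$ and $\overline b$ vanish on $\omega$. Therefore they vanish on $D$, and $F_n=0$. Induction completes the proof. \qed

We will need two known unique continuation results. Let $u$ be a smooth solution of $(\partial_t^2+P)u=0$ in $(-\tau,\tau)\times N$, where $N$ is a connected open subset of a medium, with its intrinsic distance $d_N$.
\begin{itemize}
\item[(A)] If $u=0$ on $(-\tau,\tau)\times\omega$ with $\omega\subset N$ open, then $u(t,z)=0$ whenever $|t|+d_N(z,\omega)<\tau$. See Tataru \cite{ta}, and \cite[Ch.~3]{kkl} for this global form.
\item[(B)] If $u$ vanishes to infinite order on $(-\tau,\tau)\times\{w\}$, then $u=0$ in a neighborhood of this segment. See Lebeau \cite{le} and Vessella \cite{ve}. The potential can be removed here by dividing $u$ by a positive local solution of $P\varphi=0$.
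\end{itemize}
Applying (B) on compact subsegments and then (A), we see that in case (B) the solution vanishes whenever $|t|+d_N(z,w)<\tau$.

The next lemma relates $R(x)$ to the wave kernels near the diagonal.

\begin{lemma}\label{lbc}
Let the media coincide on $U$, and let $x\in U$, $r>0$. Consider the condition
\begin{equation}\label{near}
W_1=W_2\ \text{ on }(-2r,2r)\times\omega\times\omega\ \text{ for some neighborhood }\omega\subset U\text{ of }x.
\end{equation}
If $R(x)>r$, then (\ref{near}) holds. If (\ref{near}) holds, then $R(x)\ge r$.
\end{lemma}
{\bf Proof.} Let $R(x)>r$. Take a small ball $\omega=B(x,\delta)$ with $r+\delta<R(x)$. For $f\in C_0^\infty(\omega)$ and $|t|<r$, the wave $\cos(t\sqrt{P_1})f$ has compact support in the domain of $\Phi_x$. Hence $\Phi_x$ carries it to $\cos(t\sqrt{P_2})f$. Scalar products of such waves are therefore the same in both media, and (\ref{near}) follows from $\cos2\alpha=2\cos^2\alpha-1$.

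The converse is a local version of the boundary control method. It is proved in Appendix, part II. \qed

Let us complete the proof of Theorem \ref{tR}. Fix $x_0,x\in D$ and a number
\[
0<r<\min(R(x_0),T/2).
\]
Let $h$ be supported in $(-\varepsilon,\varepsilon)$, and put $I=(-2r+\varepsilon,2r-\varepsilon)$. By (\ref{data}), the function $F=h*(W_1-W_2)$ vanishes for $t\in I$, $z=w\in D$. By Lemma \ref{lbc}, it vanishes for $t\in I$ and all $z,w$ close to $x_0$. Thus Lemma \ref{ljet} applies. For each $w\in D$, the solution $F(\cdot,\cdot,w)$ vanishes to infinite order on $I\times\{w\}$. By (A) and (B),
\[
F(t,z,w)=0\quad\text{if }\ |t|+d_D(z,w)<2r-\varepsilon.
\]
Let $h$ tend to the delta-function. We obtain (\ref{near}) at the point $x$, with any $r'<r$ in place of $r$. Lemma \ref{lbc} now gives $R(x)\ge r$. Hence
\[
\min(R(x),T/2)\ge\min(R(x_0),T/2).
\]
The points $x$ and $x_0$ can be interchanged, so $\min(R,T/2)$ is constant on $D$. \qed

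\section{Proof of Theorems \ref{tplane} and \ref{tsurf}}
{\bf Proof of Theorem \ref{tplane}.} If the coefficients agree on the indicated set, then $R\ge T/2$ on $U$, and (\ref{data}) follows from Lemma \ref{lbc}.

Conversely, let (\ref{data}) hold. The media coincide on $U$ by Lemma \ref{lU}. The map (\ref{Phi}) is conformal, and hence real-analytic in isothermal coordinates. It is the identity near $x$, so it is the identity on the whole ball. Consequently $R(x)=d_1(x,Z)$, where $Z$ is the closure of the set on which $(g_1,v_1)\ne(g_2,v_2)$.

Suppose that $R(x)<T/2$ for some $x\in U$. Move $x$ along a shortest geodesic to $Z$. Then $R$ strictly decreases, which contradicts Theorem \ref{tR}. Thus $d_1(x,Z)\geq T/2$ for all $x\in U$. \qed

Let us turn to Theorem \ref{tsurf}. Assume that (i) fails. By Theorem \ref{tR}, the function $R(x)$ is then equal to a constant $R<T/2$ on $U$. We will prove (ii) with $L=2R$. By symmetry, it is enough to consider $M_1$.

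Fix $x\in U$, and suppose that no closed geodesic of length $2R$ in $M_1$ passes through $x$. We will extend $\Phi_x$ to a larger ball, first as a local isometry and then as an isometry. This will contradict the definition of $R(x)$.

Choose a small ball $B(x,\delta)\subset U$ with $2\delta<R$. For $y$ in this ball, the map $\Phi_y$ is defined on $B_1(y,R)\supset B(x,\delta)$ and is the identity on $B(x,\delta)$.

\begin{lemma}\label{lglue}
If $\varepsilon>0$ is small, then any two maps $\Phi_y$, $y\in B(x,\varepsilon)$, agree on the intersection of their domains. Thus they define a local isometry
\[
\Phi:B_1(x,R+\varepsilon)\to M_2,\qquad v_1=v_2\circ\Phi.
\]
\end{lemma}
{\bf Proof.} We say that $y\in B(x,\delta)$ {\it covers} a path starting at $x$ if this path lies in $B_1(y,R)$. If two points cover the same path, then their maps agree near its end, by continuation along the path. A geodesic from $x$ of length less than $R$ is covered by $x$. A geodesic of length $R$ is covered by any of its points that is close to $x$ and different from $x$.

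Assume that the lemma is false. Then there are $y_n,y_n'\to x$ and $z_n$ such that $\Phi_{y_n}(z_n)\ne\Phi_{y_n'}(z_n)$. Join $y_n$ and $y_n'$ to $z_n$ by shortest geodesics $\gamma_n,\gamma_n'$. Along a subsequence, they converge to shortest geodesics $\gamma,\gamma'$ from $x$ to a point $z$, of length at most $R$. Let $y$ cover $\gamma$, and let $y'$ cover $\gamma'$.

For large $n$, the short segment from $x$ to $y_n$ followed by $\gamma_n$ is covered by both $y_n$ and $y$. So $\Phi_{y_n}(z_n)=\Phi_y(z_n)$, and similarly $\Phi_{y_n'}(z_n)=\Phi_{y'}(z_n)$. Therefore
\begin{equation}\label{germ}
\Phi_y\text{ and }\Phi_{y'}\text{ do not agree in any neighborhood of }z.
\end{equation}
In particular, no point covers both geodesics. Hence $\gamma\neq\gamma'$, and both have length $R$.

Suppose that the angle between $\gamma$ and $\gamma'$ at $x$ is less than $\pi$. By the first variation formula, a point of the bisector close to $x$ is at distance less than $\delta/2$ from both $\gamma(\delta/2)$ and $\gamma'(\delta/2)$. Such a point covers both geodesics, which is impossible.

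Suppose that the angle at $z$ is less than $\pi$. Let $O$ be a small convex disk centered at $z$ on which $\Phi_y$ and $\Phi_{y'}$ are defined. Take $z_*\in O$ on the bisector, close to $z$. Changing $\gamma$ and $\gamma'$ inside $O$, we get two paths from $x$ to $z_*$ of length less than $R$. Both are covered by $x$. They are also covered by $y$ and $y'$, respectively. Hence $\Phi_y=\Phi_x=\Phi_{y'}$ near $z_*$, and therefore $\Phi_y=\Phi_{y'}$ on $O$. This contradicts (\ref{germ}).

Both angles are thus equal to $\pi$. So $\gamma$ and $\gamma'$ form a closed geodesic of length $2R$ through $x$, contrary to our assumption. \qed

We may assume that $\varepsilon<R/2$ and $\varrho:=R+\varepsilon<T/2$.

\begin{lemma}\label{linj}
The map $\Phi$ is injective on $B_1(x,R+\varepsilon')$ for some $\varepsilon'>0$.
\end{lemma}
{\bf Proof.} Write $|z|=d_1(x,z)$. We call $(z,z')$ a {\it pair} if $z\ne z'$ and $\Phi(z)=\Phi(z')$.

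Every pair satisfies $|z|+|z'|\ge2R$. Indeed, let $|z|\le|z'|$ and $|z|+|z'|<2R$. If $|z'|<R$, put $y=x$. Otherwise, take $y$ on a shortest geodesic from $x$ to $z'$ with
\[
|z'|-R<|y|<\min(\varepsilon,R-|z|).
\]
In both cases $z,z'\in B_1(y,R)$, where $\Phi=\Phi_y$ is injective. This is a contradiction. Consequently, both points of a pair satisfy $|z|,|z'|>R-\varepsilon$.

Choose $\kappa\in(0,\varepsilon/2)$ and $\varepsilon'\in(0,\varepsilon/2)$ so that
\begin{equation}\label{exps}
2(R+\varepsilon')^2<2R^2+\varepsilon^2<(R-\varepsilon-\kappa)^2+(R+\varepsilon-\kappa)^2.
\end{equation}
Let $u_{j,s}$ be the functions (\ref{us}) for the two media, with $\varrho_0=R+\varepsilon-\kappa$. The function $u_s:=u_{1,s}$ is supported in a closed ball $Q\subset B_1(x,\varrho)$, which is centered at $x$, contains $B_1(x,\varrho_0)$, and does not depend on $s$.

The local isometry $\Phi$ preserves the potential. So it pushes compactly supported waves forward to waves, and
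\[
u_{2,s}(y)=\sum_{z\in Q,\ \Phi(z)=y}u_s(z).
\]
The number of terms is bounded, since $Q$ is compact. Next,
\[
\|u_{j,s}\|_{L^2(M_j)}^2=\int(h_s*h_s)(t)\,e_j(t,x)\,dt,
\]
and $h_s*h_s$ is supported in $(-T,T)$. By (\ref{data}), the two norms are equal. Expanding the square in the norm of $u_{2,s}$, we obtain
\begin{equation}\label{cross}
\int_Q\ \sum_{z'}u_s(z)u_s(z')\,dA_1(z)=0,
\end{equation}
where the sum is over all $z'\in Q$ that form a pair with $z$.

At both points of a pair, (\ref{var}) gives
\[
p_s\le Ce^{-(R-\varepsilon-\kappa)^2/4s},\qquad|u_s-p_s|\le Ce^{-(R+\varepsilon-\kappa)^2/4s}.
\]
Thus (\ref{cross}) and (\ref{exps}) imply that
\begin{equation}\label{upper}
\int_Q\ \sum_{z'}p_s(z)p_s(z')\,dA_1(z)\le Ce^{-(2R^2+\varepsilon^2)/4s}.
\end{equation}
Suppose that there is a pair in $B_1(x,R+\varepsilon')$. Since $\Phi$ is a local diffeomorphism, all points $z$ of some small disk belong to pairs lying in a slightly smaller ball. All terms in (\ref{upper}) are positive. By (\ref{var}), the left-hand side is then at least $c\,e^{-2(R+\varepsilon')^2/4s}$ with $c>0$. For small $s$, this contradicts (\ref{exps}). \qed

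The map $\Phi$ takes geodesics from $x$ to geodesics from $x$. Hence it maps $B_1(x,R+\varepsilon')$ onto $B_2(x,R+\varepsilon')$. By Lemma \ref{linj}, $R(x)\ge R+\varepsilon'$. This contradiction proves Theorem \ref{tsurf}. \qed

\section{Appendix}
{\bf I. Proof of (\ref{var}), (\ref{mp}).} By the finite speed of propagation, $u_s$ depends only on the medium in $B(x,\varrho)$. Take a compact smooth domain that contains the closure of this ball in its interior. Double it, and extend $g$ and $v$ smoothly. The ball and the distances from $x$ in it do not change. So we may assume that $M$ is closed.

Let $p_s(z)$ be the kernel of $e^{-sP}$ at $(z,x)$. Formula (\ref{mp}) is the classical heat expansion \cite{gi}. When $v=0$, the uniform limit in (\ref{var}) is Varadhan's formula \cite{va}. By the maximum principle, the potential changes the kernel only by a factor $e^{O(s)}$. Finally,
\[
p_s(z)-u_s(z)=\sum_nm_s(\lambda_n)\varphi_n(z)\overline{\varphi_n(x)},
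\]
where
\[
m_s(\lambda)=\int(1-\chi(t))\frac{e^{-t^2/4s}}{\sqrt{4\pi s}}\cos(t\sqrt\lambda)\,dt.
\]
The integrand vanishes near $[-\varrho_0,\varrho_0]$. We estimate it directly for bounded $\lambda$ and integrate by parts six times for large $\lambda$. This gives $|m_s(\lambda_n)|\le C(1+|\lambda_n|)^{-3}e^{-\varrho_0^2/4s}$. The sum $\sum(1+|\lambda_n|)^{-3}|\varphi_n|^2$ is bounded on $M$, and (\ref{var}) follows. \qed

{\bf II. The converse part of Lemma \ref{lbc}.} The argument uses the ideas of \cite{bk}, \cite{kkl}, \cite{hlos}. We include it in order to have the exact finite-time statement. All functions here are real-valued. We may assume that $\omega$ is a small convex ball centered at $x$, with closure in $U$.

{\it Step 1: a unitary operator.} For an open set $\omega'\subset\omega$ and $0<s\le r$, let $H_j(\omega',s)$ be the closed span of the waves
\[
\cos(t\sqrt{P_j})f,\qquad f\in C_0^\infty(\omega'),\quad|t|<s.
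\]
This space equals $L^2(\{d_j(\cdot,\omega')<s\})$. One inclusion is the finite speed of propagation. For the other, let $\psi$ be orthogonal to $H_j(\omega',s)$. Then $\cos(t\sqrt{P_j})\psi=0$ on $(-s,s)\times\omega'$. Smoothing in $t$ and using (A), we get $\psi=0$ on $\{d_j(\cdot,\omega')<s\}$.

By (\ref{near}) and the formula $2\cos\alpha\cos\beta=\cos(\alpha+\beta)+\cos(\alpha-\beta)$, scalar products of the above waves do not depend on $j$. Hence there is a unitary operator $\mathcal U:H_1(\omega,r)\to H_2(\omega,r)$ such that
\[
\mathcal U\cos(t\sqrt{P_1})f=\cos(t\sqrt{P_2})f.
\]
Taking small balls for $\omega'$, we see that $\mathcal U$ maps $L^2(B_1(y,s))$ onto $L^2(B_2(y,s))$ for all $y\in\omega$, $s\le r$. Therefore $\mathcal U$ intertwines the operators of multiplication by the functions
\[
\rho_j^y=\min(d_j(y,\cdot),r),\qquad y\in\omega.
\]

{\it Step 2: a homeomorphism.} The functions $\rho_j^y$ separate the points of $B_j(x,r)$. Indeed, suppose that they take equal values at $z\ne x$ and $z'$. Take $y\in\omega$ strictly between $x$ and $z$ on a shortest geodesic. Then $d_j(x,z')=d_j(x,y)+d_j(y,z')$. So there is a shortest geodesic to $z'$ with the same initial segment and the same length, and $z'=z$.

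Let $z\in B_1(x,r)$ and $y_1,\dots,y_m\in\omega$. Multiplication by $\sum_i(\rho_1^{y_i}-\rho_1^{y_i}(z))^2$ is not invertible on $H_1(\omega,r)$. Hence the function $\sum_i(\rho_2^{y_i}-\rho_1^{y_i}(z))^2$ has a zero in the compact set $\{d_2(\cdot,\omega)\le r\}$. By compactness, there is a point $\Phi(z)$ such that
\[
\rho_2^y(\Phi(z))=\rho_1^y(z)\quad\text{for all }y\in\omega.
\]
It lies in $B_2(x,r)$ and is unique. Uniqueness and compactness show that $\Phi$ is continuous. Interchanging the media, we see that $\Phi:B_1(x,r)\to B_2(x,r)$ is a homeomorphism. It is the identity near $x$.

{\it Step 3: the metric.} Let $z\ne x$, and take $y\in\omega$ strictly between $x$ and $z$ on a shortest geodesic. Since $\Phi$ preserves the distances to $x$ and $y$, the point $y$ also lies strictly inside a shortest geodesic from $x$ to $\Phi(z)$. Therefore $y$ is outside the cut loci of $z$ and $\Phi(z)$. The functions $d_1$ and $d_2$ are then smooth near $(y,z)$ and $(y,\Phi(z))$.

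Choose three distinct points $y_1,y_2,y_3$ close to $y$ on a curve through $y$ transversal to the segment $xy$. The differentials of $\rho_1^{y_i}$ at $z$ are pairwise independent unit covectors. The same is true for $\rho_2^{y_i}$ at $\Phi(z)$. In the local coordinates $(\rho_j^{y_1},\rho_j^{y_2})$, the map $\Phi$ is the identity. Both metrics give unit length to the same three pairwise independent covectors, so they coincide. Thus $\Phi$ is an isometry.

{\it Step 4: the potential.} The operator $\psi\mapsto(\mathcal U\psi)\circ\Phi$ is unitary on $L^2(B_1(x,r))$ and commutes with multiplication by each $\rho_1^y$. It preserves the spaces $L^2(B_1(x,s))$, $s<r$. By the Stone--Weierstrass theorem on these smaller balls, it commutes with multiplication by all continuous functions. So it is the multiplication by a measurable function $\epsilon=\pm1$.

For the smooth waves $u_j=\cos(t\sqrt{P_j})f$, $|t|<r$, we thus have $u_2\circ\Phi=\epsilon u_1$. Near a point $(t,z)$ where $u_1\ne0$, the ratio of these waves is continuous, and hence constant. Comparing the two wave equations, we get $v_1(z)=v_2(\Phi(z))$. Such points $z$ are dense in $B_1(x,r)$ by Step 1. Hence $v_1=v_2\circ\Phi$, and $R(x)\ge r$. \qed

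{\bf III. Proof of Theorem \ref{ttori}.} As in Sunada's method \cite{su}, the two surfaces cover a common base. The equality of the data comes from separation of variables. Put
\[
f(\tau)=2+\cos2\pi\tau+\tfrac12\sin4\pi\tau,\qquad q_1=f,\quad q_2=2f.
\]
Consider the metric $g=q(x)\,dx^2$, $q=q_1(x_1)+q_2(x_2)$, on the tori
\[
M_\pm=\mathbb R^2/\Gamma_\pm,\qquad\Gamma_\pm=\{(a,b)\in\mathbb Z^2:\ a\equiv\pm b\ ({\rm mod}\ 3)\}.
\]
Let $U$ be the open unit square, which embeds in both tori.

The space $L^2(M_\pm)$ is an orthogonal sum over the three roots $\alpha$ of $\alpha^3=1$. The summand for $\alpha$ consists of functions that are multiplied by $\alpha$ under the unit shift in $x_1$, and by $\alpha^{\mp1}$ under the unit shift in $x_2$. In this summand, the equation $-\Delta_gu=\lambda u$ reads $(H_1+H_2)u=0$, where $H_i=-\partial_i^2-\lambda q_i$ is self-adjoint on $L^2(0,1)$ with the corresponding quasi-periodic conditions. Its solution space is
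\[
\bigoplus_\mu\ker(H_1-\mu)\otimes\ker(H_2+\mu).
\]
In each factor, choose an orthonormal basis that is also orthogonal with the weight $q_i$. The products $\varphi(x_1)\psi(x_2)$ of basis elements are then orthogonal in $L^2(U,q\,dx)$, because
\[
\int_U q\,\varphi\psi\,\overline{\varphi'\psi'}\,dx=(q_1\varphi,\varphi')(\psi,\psi')+(\varphi,\varphi')(q_2\psi,\psi').
\]
Replacing $\psi$ by $\overline\psi$ turns such a basis for $M_+$ into such a basis for $M_-$. It preserves the norms and the pointwise moduli. So the functions (\ref{ldos}) coincide.

An isometry $M_+\to M_-$ is conformal, and therefore lifts to a similarity $x\mapsto Ax+b$ with $A\Gamma_+=\Gamma_-$. Both lattices have index three, so $A$ is orthogonal and $q(Ax+b)=q(x)$. The lowest harmonics of $q$ are directed along the axes and have different amplitudes. Hence $A={\rm diag}(\pm1,\pm1)$. A minus sign would give $f(\tau_0-\tau)=f(\tau)$ for some $\tau_0$. The first harmonic of $f$ forces $\tau_0\in\mathbb Z$, and then the second harmonic changes sign. Thus $A=I$. This is impossible, since $\Gamma_+\ne\Gamma_-$. \qed

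\end{document}
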